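\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{dsfont}
\usepackage{esint}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Px}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathds{1}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
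\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Rough transport noise and wave breaking]
{A sharp threshold for the prevention of wave breaking
by rough transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 60H50, 35B44, 35Q35}
\keywords{Hunter--Saxton equation, Camassa--Holm equation, Kraichnan noise,
wave breaking, regularisation by noise, pathwise uniqueness, peakons}

\begin{document}

\begin{abstract}
We study the periodic Hunter--Saxton and Camassa--Holm equations with the
momentum advected by a Kraichnan velocity field of spatial H\"older exponent
$\alpha\in(0,1)$ and arbitrarily small intensity. The main result is a sharp
threshold: the noise rules out wave breaking, almost surely and for all data
whose momentum is a finite measure, if and only if $\alpha\le 3/4$.
For $\alpha\ge1/2$ the solution is a finite sum of peakons at every positive
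time, and up to the threshold the noise merges peakons before their amplitudes
can blow up. For $1/2<\alpha<3/4$ no one-sided gradient bound is needed as a
selection principle: the global solution is pathwise unique among all
finite-energy weak solutions that obey the energy inequality. This is false
without noise. For $\alpha<1/2$ we obtain unique global solutions for all data
in $H^1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
In this paper we determine how rough a transport noise must be in order to stop
wave breaking in the Hunter--Saxton and Camassa--Holm equations. We work on a
stochastic basis with a complete right-continuous filtration
$\{\mathcal F_t\}$, carrying independent $\{\mathcal F_t\}$-Brownian motions
$W_k$, $k\in\Z\setminus\{0\}$. On $\T=\R/2\pi\Z$ we consider
\begin{equation}\label{eq:main}
 \d m+(u\,\pd_xm+2m\,\pd_xu)\,\d t+\sum_k\pd_x(\sigma_km)\circ\d W_k=0,
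 \qquad m=au-\pd_x^2u,
\end{equation}
with a deterministic initial velocity $u_0$. The choice $a=1$ gives the
Camassa--Holm equation. The choice $a=0$ gives the Hunter--Saxton equation,
and then $u$ is always normalised to have zero mean. In terms of $q=\pd_xu$,
the latter equation is
\begin{equation}\label{eq:HS}
 \d q+\bigl(u\,\pd_xq+\tfrac12q^2\bigr)\,\d t
 +\sum_k\sigma_k\,\pd_xq\circ\d W_k=\d c(t),
\end{equation}
where $c$ is independent of $x$ and keeps the mean of $q$ equal to zero.

The noise is of Kraichnan type. Fix $\alpha\in(0,1)$ and an intensity
$\theta>0$. Set $Q_0=0$, $Q_p=\theta\abs{p}^{-1-2\alpha}$ for
$p\in\Z\setminus\{0\}$, and
\[
 \sigma_k(x)=\sqrt{2Q_k}\cos kx,\qquad
 \sigma_{-k}(x)=\sqrt{2Q_k}\sin kx,\qquad k\ge1.
\]
Then
\begin{equation}\label{eq:cov}
 \sum_k\sigma_k(x)\sigma_k(y)=2\nu-D(x-y),\quad
 2\nu=\sum_pQ_p,\quad D(r)=\sum_pQ_p(1-\cos pr),
\end{equation}
and $D(r)$ is comparable to $\abs{r}^{2\alpha}$ near $0$. We interpret
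\eqref{eq:main} through its It\^o form
\begin{gather}
 \d m+\pd_xB(u)\,\d t+\sum_k\pd_x(\sigma_km)\,\d W_k=\nu\,\pd_x^2m\,\d t,
 \label{eq:ito}\\
 B(u)=um+\tfrac12(au^2-q^2)=\tfrac{3a}2u^2+\tfrac12q^2-\pd_x(uq).
 \label{eq:B}
\end{gather}

Let $\tau$ be a bounded stopping time. A \emph{weak solution} on $[0,\tau]$ is
an adapted process $u$, with paths that are weakly continuous in $H^1$ and
belong to $L^2(0,\tau;H^{3/2-\alpha})$, such that each Fourier mode of
\eqref{eq:ito} holds. The $L^2$ condition makes the stochastic integrals well
defined, and it is automatic if $\alpha\ge\frac12$. Let $\cM$ be the space of
finite signed measures on $\T$. We call a weak solution \emph{regular} if,
almost surely,
\begin{align*}
 &\sup_{t\le\tau}\norm{m(t)}_{\cM}<\infty &&\text{when }\alpha\ge\tfrac12,\\
 &u\in L^2(0,\tau;H^\varrho)\text{ for some fixed }\varrho>\tfrac32
 &&\text{when }\alpha<\tfrac12 .
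\end{align*}
A solution on $[0,\zeta)$ is a solution on each $[0,\tau_n]$, for some stopping
times $\tau_n\uparrow\zeta$. Our main result covers, in particular, all smooth
data.

\begin{thm}\label{thm:main}
Let $\theta>0$, and suppose that $m_0=au_0-\pd_x^2u_0\in\cM$. There is a
pathwise unique regular solution of \eqref{eq:main} on a maximal interval
$[0,\zeta)$, with $\zeta>0$.
\begin{itemize}
\item[(i)] If $\alpha\le\frac34$, then almost surely $\zeta=\infty$ and
$\sup_{t\le T}\norm{\pd_xu(t)}_{L^\infty}<\infty$ for every $T$.
\item[(ii)] If $\alpha>\frac34$, then for every $\eta>0$ there is
$u_0\in C^\infty(\T)$, bounded in $H^1$ independently of $\eta$, such that
$\Px(\zeta\le\eta)\ge1-\eta$. On $\{\zeta<\infty\}$ the wave breaks: $u$ stays
bounded and $\inf_x\pd_xu(t,x)\to-\infty$ as $t\uparrow\zeta$.
\item[(iii)] If $\alpha\ge\frac12$, then almost surely $m(t)$ is a finite sum
of Dirac masses for every $t\in(0,\zeta)$.
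\end{itemize}
\end{thm}

To state the second result, let $G$ be the Green function of $a-\pd_x^2$, so
that $u=G*m$. We have $G''=\Gamma-\delta_0$, where $\Gamma=G$ if $a=1$ and
$\Gamma=1/2\pi$ if $a=0$. The energy and its It\^o correction are
\[
 \cE(u)=\fint_\T(au^2+q^2)\,\d x,\qquad
 \cI(u)=\frac1{2\pi}\iint(D\Gamma)(x-y)\,m(\d x)\,m(\d y).
\]
For $\alpha\ge\frac12$ the form $\cI$ is bounded on $H^1$,
cf.~\eqref{eq:I}. A weak solution satisfies the \emph{energy inequality} if
\begin{equation}\label{eq:energy-ineq}
 \Ex\,\cE(u(\tau'))\le\cE(u_0)+\Ex\int_0^{\tau'}\cI(u)\,\d t
\end{equation}
for every stopping time $\tau'\le\tau$ such that $\norm{u}_{H^1}$ is bounded by
a constant on $[0,\tau']$.

\begin{thm}\label{thm:leray}
Let $\frac12<\alpha<\frac34$ and $m_0\in\cM$. The global solution of
Theorem~\ref{thm:main} satisfies \eqref{eq:energy-ineq} with equality. Every
weak solution with datum $u_0$ that satisfies the energy inequality is
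indistinguishable from it.
\end{thm}

For $\theta=0$ we have $\cI=0$, and Theorem~\ref{thm:leray} fails. Indeed, the
conservative and the dissipative continuations of a peakon--antipeakon
collision both satisfy \eqref{eq:energy-ineq}. For rougher noise we can allow
all data of finite energy.

\begin{thm}\label{thm:rough}
Let $\alpha<\frac12$ and $u_0\in H^1$. There is a pathwise unique global
regular solution. Almost surely, it belongs to $L^2(0,T;H^\varrho)$ for all
$\varrho<2-\alpha$, and $\pd_xu$ is bounded on $[t_0,T]\times\T$ for all
$0<t_0<T$. If $u_0$ is Lipschitz, one may take $t_0=0$.
\end{thm}

The central part of the paper is the range $\alpha\ge\frac12$, where particles
carried by the noise coalesce. In Section~\ref{sec:unique} we prove an $L^1$
stability estimate for the slope, which requires a one-sided gradient bound for
one of the two solutions. We then show that, for $\frac12<\alpha<\frac34$, this
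bound follows from the energy inequality. In Section~\ref{sec:exist} we
construct the solution as the limit of a Cauchy sequence of multipeakons. We
also show that the expected number of peakons at a positive time stays bounded
along the sequence. This reduces wave breaking to a finite-dimensional
question, which is settled in Section~\ref{sec:break}. The range
$\alpha<\frac12$ rests on a different mechanism and is treated in
Section~\ref{sec:rough}.

\begin{rem}
Several questions are left open. Theorem~\ref{thm:leray} does not include the
endpoints $\alpha=\frac12,\frac34$. For $\alpha\ge\frac12$ we do not treat
general $H^1$ data, and for $\alpha>\frac34$ we do not continue solutions past
$\zeta$. For $\alpha<\frac12$ we claim uniqueness only among regular solutions.
In that range the noise alone generates both a diffusive and a coalescing flow
\cite{EV,LJR2}.
\end{rem}

\subsection{Background}
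The Hunter--Saxton equation \cite{HS} and the Camassa--Holm equation \cite{CH}
develop unbounded slopes in finite time from smooth data \cite{HS,CE}. Weak
solutions continue past this time, but not uniquely \cite{HZ,BC1,BC2}.
Dissipative solutions are selected by a one-sided bound on $\pd_xu$; see
\cite{Daf,Jam,Gru} for their uniqueness. Solutions with measure-valued momentum
go back to \cite{CM}.

Previous work on these equations with transport noise concerns noise
coefficients that are at least Lipschitz. Local well-posedness for the
Camassa--Holm equation was proved in \cite{ABD}, and the persistence of wave
breaking was studied in \cite{CrH}. Holden, Karlsen and Pang \cite{HKP1}
constructed conservative and dissipative solutions of the Hunter--Saxton
equation with a linear noise coefficient, and found the law of the breaking
time. With Galimberti, they constructed dissipative martingale solutions of the
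Camassa--Holm equation \cite{GHKP}. We are not aware of an earlier result in
which a transport noise prevents wave breaking, or replaces the selection
principle, for either equation.

Transport noise restores uniqueness for linear equations with an irregular
deterministic drift \cite{FGP1}. The same paper shows that this can fail for a
random drift, which is the basic obstacle for nonlinear equations. Noise is
known to prevent the collapse of point vortices and point charges
\cite{FGP2,DFV}. For the three-dimensional Navier--Stokes equations, suitably
chosen transport noise suppresses blow-up with high probability \cite{FL,Agr}.

The closest earlier work concerns the rough noise of Kraichnan \cite{Kra},
whose flows were classified by Le Jan and Raimond \cite{LJR1,LJR2}. Coghi and
Maurelli \cite{CoM} discovered that it dissipates negative Sobolev norms, and
deduced uniqueness results for the two-dimensional Euler equations; see also
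\cite{GGM,BGM,BG}. Drivas, Galeati and Pappalettera \cite{DGP} proved anomalous
regularisation for linear transport throughout the diffusive regime, in
dimensions $d\ge2$. Section~\ref{sec:rough} adapts the method of \cite{CoM,GGM}
to our equations. The idea of reading off regularity from a two-point energy
balance, used in Proposition~\ref{prop:reg}, appears in \cite{DGP}.

These regularisation results rely on the splitting of particle trajectories. In
one dimension splitting occurs only for $\alpha<\frac12$. For
$\alpha\ge\frac12$ the Yamada--Watanabe condition \cite{YW} holds and
trajectories coalesce \cite{Har}. Theorems~\ref{thm:main} and \ref{thm:leray}
show that coalescence also regularises, and that it sets the threshold.

\subsection{Motivation}
Our starting point is the paper \cite{HKP2} of Holden, Karlsen and Pang. They
prove well-posedness of the characteristic equation
$\d X=u(t,X)\,\d t+\sigma(X)\circ\d W$ for a random drift $u\in\dot H^1$ that
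obeys a one-sided gradient bound. Their aim is uniqueness for the stochastic
Hunter--Saxton equation, where that bound is imposed as a selection principle.
We ask whether noise in the characteristics can make the selection principle
unnecessary.

The noise term in \cite{HKP1,HKP2} is $\pd_x(\sigma q)\circ\d W$. Its
zeroth-order part $\sigma'q\circ\d W$ contributes $(\sigma')^2q^2$ to the
energy balance, and $\sum_k(\sigma_k')^2=\infty$ for rough noise. Equation
\eqref{eq:HS} keeps only the transport part $\sigma\pd_xq\circ\d W$, which
leaves the form of the characteristic equation unchanged. Our results therefore
do not address uniqueness for the equation in \cite{HKP1}.

The exponent $\frac34$ has a simple heuristic explanation. If a wave breaks at
time $T$, its front has slope about $-2/(T-t)$ and width $r\sim(T-t)^2$. The
noise perturbs $\log r$ with quadratic variation
\[
 \int^T\frac{2D(r)}{r^2}\,\d t\sim\int^T(T-t)^{4\alpha-4}\,\d t,
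\]
which diverges exactly when $\alpha\le\frac34$. In that case the noise closes
the front while its slope is still finite.

\section{Preliminaries}\label{sec:prelim}

We set $\hat f(j)=\fint fe^{-ijx}\,\d x$, $\jb{j}=(1+j^2)^{1/2}$ and
$\Delta_rf=f(\cdot+r)-f$. Norms in $L^p$ refer to $\d x/2\pi$, and convolutions
to $\d x$. Implicit constants in $\lesssim$ and $\asymp$ may depend on
$\alpha$, $\theta$, and on the bounds $R$, $T$ fixed in the statement at hand.
The letter $M$ denotes a continuous local martingale, which may change from
line to line.

We often localise as follows. For a weakly continuous adapted process, the
first time that a weakly lower semicontinuous norm exceeds $R$ is a stopping
time. If the norm is at most $R$ initially, it remains so up to and including
that time.

By the classical expansion of $\sum_{p\ge1}p^{-1-2\alpha}\cos pr$, on
$\abs r<2\pi$ the function $D$ is a positive multiple of $\abs{r}^{2\alpha}$
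plus an even analytic function vanishing at $0$. Also, $D>0$ on $(0,2\pi)$.
Hence
\begin{equation}\label{eq:D}
 D(r)\asymp\abs{r}^{2\alpha},\quad\abs{D'(r)}\lesssim\abs{r}^{2\alpha-1},\quad
 \abs{D''(r)}\lesssim\abs{r}^{2\alpha-2},\qquad 0<\abs r\le\pi .
\end{equation}

Momenta, and differences of momenta, satisfy equations of the form
\begin{equation}\label{eq:w}
 \d w+\pd_xF\,\d t+\sum_k\pd_x(\sigma_kw)\,\d W_k=\nu\,\pd_x^2w\,\d t .
\end{equation}
The mean $\hat w(0)$ is constant in time. If it vanishes, $w$ has a periodic
primitive $y$ with
\begin{equation}\label{eq:prim}
 \d y+F\,\d t+\sum_k\sigma_k\pd_xy\,\d W_k=\nu\,\pd_x^2y\,\d t .
\end{equation}
The zero mode of \eqref{eq:prim} defines the mean of $y$, whose initial value
we are free to choose. We have
\begin{equation}\label{eq:vy}
 G*w=G'*y,\qquad\pd_x(G*w)=\Gamma*y-y .
\end{equation}

For an even function $h$ on $\Z$, put
\begin{gather*}
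 Lh(l)=\sum_pQ_p\bigl(h(l+p)-h(l)\bigr),\qquad
 \cE_h(w)=\sum_{j\ne0}h(j)\frac{\abs{\hat w(j)}^2}{j^2},\\
 \cN_h=-2\operatorname{Re}\sum_{j\neq0}h(j)\,
 \overline{\Bigl(\frac{\hat w(j)}{ij}\Bigr)}\,\hat F(j).
\end{gather*}

\begin{lem}\label{lem:fourier}
Let $w$ satisfy \eqref{eq:w}, and let $h$ be even and finitely supported, with
$h(0)=0$. Then
\begin{equation}\label{eq:fourier}
 \d\cE_h(w)=\Bigl(\cN_h+\sum_lLh(l)\abs{\hat w(l)}^2\Bigr)\d t+\d M .
\end{equation}
Suppose that $\alpha\ge\frac12$, and that $w$ and $F$ are bounded in $H^{-1}$
on $[0,\tau]$, where $\tau\le T$. Then the expectation of \eqref{eq:fourier},
integrated over $[0,\tau]$, holds without the martingale for every even $h$
with $h(0)=0$ and $h(j)=O(j^{-2})$.
\end{lem}

\begin{proof}
Direct calculation gives
$\sum_k|\widehat{\sigma_kw}(j)|^2=\sum_pQ_p\abs{\hat w(j+p)}^2$. By It\^o's
formula, the noise and the term $\nu\pd_x^2w$ therefore contribute
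\[
 \sum_pQ_p\bigl(\abs{\hat w(j+p)}^2-\abs{\hat w(j)}^2\bigr)
\]
to the drift of $j^{-2}\abs{\hat w(j)}^2$. Multiply by $h(j)$ and sum to get
\eqref{eq:fourier}. Under the additional assumptions, the martingale in each
mode is square integrable. Since $Q_p\lesssim p^{-2}$, we have
$\sum_j\jb j^{-2}Q_{l-j}\lesssim\jb l^{-2}$, so the expectations can be summed
by dominated convergence.
\end{proof}

Let $\gamma(j)=\int_\T\Gamma e^{-ijx}\,\d x$. Thus $\gamma(j)=\jb j^{-2}$ if
$a=1$, and $\gamma=\one_{\{0\}}$ if $a=0$. Then
$\cE(u)=\cE_{1-\gamma}(m)+\abs{\hat m(0)}^2$. Since $-L\gamma\le2\nu\gamma$, we
have
\begin{equation}\label{eq:I}
 \cI(u)=-\sum_lL\gamma(l)\abs{\hat m(l)}^2\le2\nu\,\cE(u),
 \qquad\abs{\cI(u)}\lesssim\cE(u)\quad\text{if }\alpha\ge\tfrac12 .
\end{equation}

\section{Pathwise uniqueness}\label{sec:unique}

In this section $\alpha\ge\frac12$, and $\tau\le T$ is a stopping time. We
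begin with a chain rule. It uses the following condition on a process $y$:
\begin{equation}\label{eq:onsager}
 \alpha>\tfrac12\quad\text{and}\quad
 \Ex\int_0^\tau\norm{\Delta_ry}_{L^2}^2\,\d t=o\bigl(\abs r^{2-2\alpha}\bigr)
 \quad\text{as }r\to0 .
\end{equation}
For $\alpha>\frac12$, any process that is bounded in $BV$ satisfies
\eqref{eq:onsager}, because
$\norm{\Delta_ry}_{L^2}^2\lesssim\abs r\norm{\pd_xy}_\cM^2$.

\begin{lem}\label{lem:chain}
Let $u,y,f,\mu$ be progressively measurable, with $y$ weakly continuous in
$L^2$ and $\norm u_{H^1}+\norm y_{L^2}+\norm f_{L^1}+\norm\mu_\cM\le R$ on
$[0,\tau]$. Suppose that
\begin{equation}\label{eq:y}
 \d y+u\,\pd_xy\,\d t+\sum_k\sigma_k\pd_xy\,\d W_k
 =\nu\,\pd_x^2y\,\d t+(f+\mu)\,\d t .
\end{equation}
Assume either that $\norm{\pd_xy}_\cM\le R$ on $[0,\tau]$, or that
\eqref{eq:onsager} holds. If $\beta'$ is bounded and Lipschitz, then, with
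$q=\pd_xu$,
\begin{multline*}
 \Ex\int_\T\beta(y)\,\d x\,\Big|_0^\tau\le
 \Ex\int_0^\tau\!\!\int_\T\bigl(q\beta(y)+\beta'(y)f\bigr)\,\d x\,\d t\\
 +\Ex\int_0^\tau\bigl((\sup\beta')\,\mu^+(\T)-(\inf\beta')\,\mu^-(\T)\bigr)\,\d t .
\end{multline*}
\end{lem}

\begin{proof}
By approximation we may assume that $\beta\in C^2$. A subscript $\ep$ denotes
convolution with an even nonnegative mollifier $\phi_\ep$, supported in
$(-\ep,\ep)$. We apply It\^o's formula to $\beta(y_\ep(t,x))$ and integrate in
$x$:
\[
 \d\int\beta(y_\ep)\,\d x=\int\bigl(q\beta(y_\ep)
 +\beta'(y_\ep)(f_\ep+\mu_\ep-c_\ep)\bigr)\,\d x\,\d t+\Xi_\ep\,\d t+\d M .
\]
Here $M$ is square integrable, and $c_\ep=(u\pd_xy)_\ep-u\pd_xy_\ep$. By the
commutator lemma of DiPerna and Lions \cite{DL}, $c_\ep\to0$ in $L^1$ and
$\norm{c_\ep}_{L^1}\lesssim\norm q_{L^2}\norm y_{L^2}$. By \eqref{eq:cov}, the
remaining term is
\begin{align*}
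 \Xi_\ep&=\int\beta''(y_\ep)\Bigl(\frac12\sum_k\abs{(\sigma_k\pd_xy)_\ep}^2
 -\nu\abs{\pd_xy_\ep}^2\Bigr)\d x\\
 &=-\frac12\int\beta''(y_\ep(x))\iint k_x(z,z')\,\pd_xy(z)\,\pd_xy(z')
 \,\d z\,\d z'\,\d x,
\end{align*}
where $k_x(z,z')=\phi_\ep(x-z)\phi_\ep(x-z')D(z-z')$. It suffices to show that
$\Ex\int_0^\tau\abs{\Xi_\ep}\,\d t\to0$.

Suppose first that $\pd_xy$ is a bounded measure. Since $D(r)\lesssim\abs r$,
we have $\int k_x\,\d x\lesssim\one_{\{0<\abs{z-z'}<2\ep\}}$, and dominated
convergence applies.

Suppose next that \eqref{eq:onsager} holds. We integrate by parts in $z$ and
$z'$, replacing $y$ by $y-y(x)$. By \eqref{eq:D},
$\abs{\pd_z\pd_{z'}k_x}\lesssim\ep^{-2}\abs{z-z'}^{2\alpha-2}$, and this kernel
is supported in $\abs{z-x},\abs{z'-x}<\ep$. Its integral in either variable is
$O(\ep^{2\alpha-3})$, because $\alpha>\frac12$. Hence
\[
 \abs{\Xi_\ep}\lesssim\ep^{2\alpha-3}\int_{\abs r<\ep}
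 \norm{\Delta_ry}_{L^2}^2\,\d r,
\]
and \eqref{eq:onsager} gives the claim.
\end{proof}

\begin{prop}[Stability]\label{prop:stab}
Let $u_1,u_2$ be weak solutions on $[0,\tau]$ whose momenta have the same mean.
Suppose that
\[
 \norm{u_1}_{H^1}\le R,\qquad q_1\le R,\qquad\norm{m_2}_\cM\le R
 \qquad\text{on }[0,\tau].
\]
Assume either that $\norm{m_1}_\cM\le R$ on $[0,\tau]$, or that $q_1$ satisfies
\eqref{eq:onsager}. Then $v=u_1-u_2$ satisfies
$\Ex\norm{v(\tau)}_{W^{1,1}}\lesssim\norm{v(0)}_{W^{1,1}}$.
\end{prop}

\begin{proof}
Let $y$ be the primitive \eqref{eq:prim} of $m_1-m_2$, with mean zero at $t=0$.
Then $\norm{y(0)}_{L^1}\lesssim\norm{v(0)}_{W^{1,1}}$. By \eqref{eq:vy},
\[
 q_1-q_2=\Gamma*y-y,\qquad
 \norm v_{W^{1,1}}+\norm{\Gamma*y}_{L^\infty}\lesssim\norm y_{L^1}.
\]
By \eqref{eq:B}, $y$ solves \eqref{eq:y} with
\[
 u=u_1,\qquad f=\tfrac12(q_1^2-q_2^2)-\tfrac a2(u_1^2-u_2^2),\qquad\mu=-vm_2 .
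\]
We may assume that $\norm y_{L^2}$ is bounded, by stopping and Fatou's lemma,
since the final constant will not depend on this bound. The functions $q_2$ and
$\Gamma*y$ are then bounded in $BV$, so Lemma~\ref{lem:chain} applies.

Take $\beta(z)=(z^2+\eta^2)^{1/2}$ and send $\eta\to0$. The measure term and
the part of $f$ containing $a$ contribute $O(\norm y_{L^1})$. The rest is
\begin{multline*}
 \int\Bigl(q_1\abs y+\tfrac12\sgn(y)(q_1+q_2)(\Gamma*y-y)\Bigr)\d x\\
 \le\frac12\int(q_1-q_2)\abs y\,\d x+C\norm y_{L^1}\le C'\norm y_{L^1},
\end{multline*}
because $q_1\le R$ and $\norm{q_2}_{L^\infty}\lesssim1$. We use this estimate on
$[0,t\wedge\tau]$ and conclude by Gronwall's inequality.
\end{proof}

We now show that the energy inequality supplies the hypotheses on $u_1$.

\begin{prop}\label{prop:reg}
Let $\frac12<\alpha<\frac34$, and let $u$ be a weak solution with
$\norm u_{H^1}\le R$ on $[0,\tau]$. Set
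\[
 \cD=\cE(u_0)-\Ex\,\cE(u(\tau))+\Ex\int_0^\tau\cI(u)\,\d t .
\]
Then $\Ex\int_0^\tau\norm q_{L^3}^3\,\d t<\infty$. If $\cD\ge0$, then $q$
satisfies \eqref{eq:onsager}. If $\norm m_\cM\le R$ on $[0,\tau]$, then
$\cD=0$.
\end{prop}

\begin{proof}
Let $n$ be the mean-zero primitive of $m-\hat m(0)$. Then
$\hat n(j)=-(1+aj^{-2})\hat q(j)$ for $j\ne0$, so $n+q$ is bounded in $H^2$.
Fix a nonnegative $\varphi\in C_c^\infty(1,2)$ with integral one, and put
\begin{gather*}
 S(r)=\Ex\int_0^\tau\norm{\Delta_rn}_{L^2}^2\,\d t,\qquad
 \tilde S(\ep)=\int\varphi(z)S(\ep z)\,\d z,\\
 \Theta(\ep)=2\tilde S(\ep)-3\tilde S(2\ep)+\tilde S(4\ep).
\end{gather*}
The functions $S,\tilde S$ are nonnegative, bounded, and tend to zero at the
origin. Since $\int\varphi(z)(1-\cos z\xi)\,\d z\asymp\min(1,\xi^2)$,
Parseval's identity gives $S(\ep)\lesssim\tilde S(\ep)$.

\smallskip\noindent\emph{Step 1: a recursion.}
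Let $0<\kappa<1$. We claim that
\begin{equation}\label{eq:rec}
 \Theta(\ep)\ge-O(\ep^\kappa)\ \Longrightarrow\ S(\ep)=O(\ep^\kappa),
\end{equation}
and that the same holds with $o$ in place of $O$. Indeed,
$b(\ep)=2\tilde S(\ep)-\tilde S(2\ep)$ satisfies $b(\ep)-b(2\ep)=\Theta(\ep)$
and $b(0+)=0$. Thus $b(\ep)=-\sum_{i\ge1}\Theta(2^{-i}\ep)\le O(\ep^\kappa)$.
It follows that $g(\ep)=\ep^{-\kappa}\tilde S(\ep)\ge0$ satisfies
\[
 g(\ep)\le2^{\kappa-1}g(2\ep)+O(1).
\]
As $2^{\kappa-1}<1$, iteration gives the claim. The proof with $o$ is
identical.

\smallskip\noindent\emph{Step 2: the balance at scale $\ep$.}
Let $\psi$ vanish near $0$ and satisfy
\[
 \psi''(z)=2\varphi(z)-\tfrac32\varphi(z/2)+\tfrac14\varphi(z/4).
\]
This is an average of nonnegative tent functions with corners at $s,2s,4s$,
where $s\in(1,2)$. So $\psi\ge0$, and $\psi$ is supported in $(1,8)$. For
$\ep<\pi/8$ and $\abs r\le\pi$, define
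\[
 K_\ep(r)=\lambda_\ep\frac{\psi(\abs r/\ep)}{D(r)},\qquad
 k_\ep(j)=\int_\T K_\ep e^{-ijr}\,\d r,
\]
with $\lambda_\ep$ chosen so that $k_\ep(0)=1$. Let
$\chi_\ep=(16\ep)^{-1}\one_{(-8\ep,8\ep)}$. By \eqref{eq:D},
$\lambda_\ep\asymp\ep^{2\alpha-1}$ and
$K_\ep+\ep\abs{K_\ep'}\lesssim\chi_\ep$. Moreover,
\[
 Lk_\ep(l)=-\int_\T DK_\ep\cos lr\,\d r
 =-\lambda_\ep\int_{-\pi}^\pi\psi(\abs r/\ep)\cos lr\,\d r .
\]
We integrate by parts twice when $l\neq0$, and use $\int\psi''=0$. This gives
\[
 \sum_lLk_\ep(l)\abs{\hat m(l)}^2
 =-\frac{\lambda_\ep}\ep\int_0^\infty\psi''(z)\norm{\Delta_{\ep z}n}_{L^2}^2\,\d z
 +O(\ep^{2\alpha}).
\]
Apply Lemma~\ref{lem:fourier} with $h=k_\ep-\gamma$, and write $\cN_\ep$ for
$\cN_h$. These weights are uniformly bounded and converge pointwise to
$1-\gamma$. By \eqref{eq:I} and dominated convergence,
\begin{equation}\label{eq:balance}
 \frac{\lambda_\ep}\ep\,\Theta(\ep)=\cD+\Ex\int_0^\tau\cN_\ep\,\d t+o(1),
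 \qquad\frac{\lambda_\ep}\ep\asymp\ep^{2\alpha-2}.
\end{equation}

\smallskip\noindent\emph{Step 3: the nonlinear term.}
For $j\ne0$ we have
$h(j)(1+aj^{-2})=k_\ep(j)+aj^{-2}(k_\ep(j)-1)$. Since
$\norm{B(u)}_{H^{-1}}\lesssim\norm u_{H^1}^2$, the last summand contributes
$O(\norm u_{H^1}^3)$ to $\cN_\ep$. As $K_\ep'$ is odd, the contribution of
$k_\ep$ is
\begin{multline*}
 2\fint(K_\ep*q)B(u)\,\d x=\fint(K_\ep*q)(3au^2+q^2)\,\d x\\
 +\fint\!\!\int K_\ep'(x-z)\bigl(u(x)-u(z)\bigr)q(z)q(x)\,\d z\,\d x .
\end{multline*}
In the last integral, $\abs{u(x)-u(z)}\lesssim\ep(\chi_\ep*\abs q)(x)$.
H\"older's inequality therefore yields
\begin{equation}\label{eq:flux}
 \abs{\cN_\ep}\lesssim\norm u_{H^1}^3
 +\norm{\chi_\ep*\abs q}_{L^p}\norm q_{L^{2p'}}^2,
 \qquad2\le p\le\infty,\quad\tfrac1p+\tfrac1{p'}=1 .
\end{equation}
The same estimates with $p=3$ show that $\cN_\ep$ is the diagonal of a
trilinear form on $W^{1,3}$, bounded uniformly in $\ep$. For smooth $u$ we have
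$\cN_\ep\to2\fint qB(u)\,\d x=0$. By density, $\cN_\ep\to0$ for every
$u\in W^{1,3}$.

\smallskip\noindent\emph{Step 4: bootstrap.}
Suppose that $\Ex\int_0^\tau\norm q_{H^s}^2\,\d t<\infty$ for some
$s\in[0,\frac14]$, as is true for $s=0$. Take $1/p=2s$ in \eqref{eq:flux}. Then
$H^s\subset L^{2p'}$ and
$\norm{\chi_\ep*\abs q}_{L^p}\lesssim\ep^{2s-1/2}$. By \eqref{eq:balance},
\[
 \abs{\Theta(\ep)}\lesssim\ep^\kappa,\qquad
 \kappa=\tfrac32-2\alpha+2s\in(0,1).
\]
By \eqref{eq:rec}, $\Ex\int_0^\tau\norm q_{H^{s'}}^2\,\d t<\infty$ for every
$s'<s+\frac34-\alpha$. We reach $s=\frac14$ in finitely many steps. Since
$\norm q_{L^3}^3\lesssim\norm q_{L^2}\norm q_{H^{1/4}}^2$, the first assertion
follows.

By Step 3 and dominated convergence, \eqref{eq:balance} now reads
$\lambda_\ep\ep^{-1}\Theta(\ep)\to\cD$. If $\cD\ge0$, then
$\Theta(\ep)\ge-o(\ep^{2-2\alpha})$. As $2-2\alpha<1$, Step 1 gives
\eqref{eq:onsager} for $n$, and hence for $q$. If $m$ is a bounded measure,
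then $\Theta(\ep)=O(\ep)$, which forces $\cD=0$.
\end{proof}

\begin{lem}[One-sided bound]\label{lem:oneside}
In the setting of Proposition~\ref{prop:reg}, suppose that $\cD\ge0$ and
$m_0\in\cM$. There are stopping times $\tau_n\le\tau$ and constants $C_n$ such
that $q\le C_n$ on $[0,\tau_n]\times\T$, and almost surely $\tau_n=\tau$ for
large $n$.
\end{lem}

\begin{proof}
We apply a minimum principle to a primitive of $m$. To make the primitive
periodic, we first subtract a moving point mass.

Let $\mu_0=m_0(\T)$, let $U$ be a constant with $\abs u\le U$ on $[0,\tau]$,
and put $b=U\sgn\mu_0$. Since
$\sum_k\abs{\sigma_k(x)-\sigma_k(x')}^2\lesssim\abs{x-x'}$, the
Yamada--Watanabe theorem \cite{YW} gives a strong solution of
\[
 \d X=b\,\d t+\sum_k\sigma_k(X)\,\d W_k,\qquad X(0)=0 .
\]
Then $w=m-\mu_0\delta_X$ has mean zero and satisfies \eqref{eq:w} with
$F=B(u)-\mu_0b\,\delta_X$. Take its primitive \eqref{eq:prim}, with a
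nonnegative initial value, and add $U^2t/2$. The resulting process $y$ solves
\eqref{eq:y} with
\[
 f=\tfrac12(q^2+U^2-au^2)\ge\tfrac12q^2,\qquad
 \mu=\mu_0\bigl(b-u(X)\bigr)\delta_X\ge0 .
\]
By \eqref{eq:vy}, $q=-y+g$, where $g=\Gamma*y+\mu_0G'(\cdot-X)$. Let $\tau_n$
be the minimum of $\tau$ and the first time that $\norm y_{L^2}>n$, for large
$n$. On $[0,\tau_n]$ the function $g$ is bounded in $BV$ and in $L^\infty$. By
Proposition~\ref{prop:reg}, $y$ satisfies \eqref{eq:onsager} there, and is in
$L^3$ with respect to $(\omega,t,x)$.

Write $z_-=\max(-z,0)$. We apply Lemma~\ref{lem:chain} with
\[
 \beta_\lambda(z)=z_-^2\quad(z\ge-\lambda),\qquad
 \beta_\lambda(z)=2\lambda z_--\lambda^2\quad(z<-\lambda).
\]
The measure term vanishes, since $\sup\beta_\lambda'=0$ and $\mu^-=0$. Where
$0<y_-\le\lambda$, we have $q=y_-+g$, and the cubic terms cancel:
\[
 q\beta_\lambda(y)+\beta_\lambda'(y)f\le qy_-^2-y_-q^2
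 =-gy_-^2-g^2y_-\le\abs g\beta_\lambda(y).
\]
Where $y_->\lambda$, the left-hand side is at most $2\abs qy^2$. By Gronwall's
inequality,
\[
 \Ex\int\beta_\lambda\bigl(y(t\wedge\tau_n)\bigr)\,\d x\lesssim_n
 \Ex\int_0^{\tau_n}\!\!\int_{\{y<-\lambda\}}\abs qy^2\,\d x\,\d t,
\]
and the right-hand side tends to zero as $\lambda\to\infty$. Thus $y\ge0$, and
$q\le g\le C_n$ on $[0,\tau_n]$.
\end{proof}

\begin{thm}[Pathwise uniqueness]\label{thm:unique}
Let $\alpha\ge\frac12$, and let $u_1,u_2$ be weak solutions on $[0,\tau]$ with
the same datum. Suppose that $u_2$ is regular. If $u_1$ is regular, or if
$\frac12<\alpha<\frac34$ and $u_1$ satisfies the energy inequality, then $u_1$
and $u_2$ are indistinguishable.
\end{thm}

\begin{proof}
After localisation, the hypotheses of Proposition~\ref{prop:stab} hold. In the
second case this follows from Proposition~\ref{prop:reg} and
Lemma~\ref{lem:oneside}. Apply Proposition~\ref{prop:stab} at $t\wedge\tau$ for
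rational $t$, and use the weak continuity of the paths.
\end{proof}

\section{Existence of solution}\label{sec:exist}

We keep the assumption $\alpha\ge\frac12$. A \emph{multipeakon} is a velocity
with momentum
\[
 m=\sum_{i=1}^Np_i\delta_{x_i},\qquad x_1<\dots<x_N<x_{N+1}:=x_1+2\pi .
\]
In this case $\frac12\pd_x(au^2-q^2)=qm$, where $q(x_i)$ means the average of
the two one-sided limits. By It\^o's formula, $m$ solves \eqref{eq:ito}
provided that
\begin{equation}\label{eq:peakon}
 \d x_i=u(x_i)\,\d t+\sum_k\sigma_k(x_i)\,\d W_k,\qquad
 \d p_i=-p_i\,q(x_i)\,\d t .
\end{equation}

On ordered configurations, the drift in \eqref{eq:peakon} is the restriction of
a smooth function of $(x,p)$. The coefficients are continuous, so local weak
solutions exist. The noise in the $i$th equation depends only on $x_i$, and
$\sum_k\abs{\sigma_k(x)-\sigma_k(x')}^2\lesssim\abs{x-x'}$. Hence the
difference of the $i$th positions of two solutions has no local time at zero,
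and Tanaka's formula with Gronwall's inequality gives pathwise uniqueness. By
\cite{YW}, there is a strong solution up to the first collision or explosion.

When particles collide, we merge them, add their amplitudes, and restart. This
leaves $m$ unchanged and happens at most $N-1$ times. We obtain a regular
solution on an interval $[0,\zeta)$, with $\norm m_\cM$ unbounded near $\zeta$
if $\zeta<\infty$. Merging does not increase $\sum\abs{p_i}$, so
\begin{equation}\label{eq:TV}
 \norm{m(t)}_\cM\le\norm{m_0}_\cM\exp\int_0^t\norm q_{L^\infty}\,\d s,
 \qquad\norm q_{L^\infty}\le C_0\norm m_\cM .
\end{equation}

The drift in \eqref{eq:peakon} is the Hamiltonian vector field of
$\pi\cE=\frac12\sum p_ip_jG(x_i-x_j)$. Thus It\^o's formula gives
$\d\cE=\cI\,\d t+\d M$. By \eqref{eq:I}, $e^{-2\nu t}\cE$ is a nonnegative
local supermartingale, and
\begin{equation}\label{eq:Emax}
 \Px\Bigl(\sup_{t<\zeta\wedge T}\cE(u(t))\ge R\Bigr)\le e^{2\nu T}\cE(u_0)/R .
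\end{equation}

The next lemma is a version, with drift, of the familiar fact that a coalescing
flow leaves only finitely many particles at positive times.

\begin{lem}\label{lem:count}
Let $u$ be a multipeakon solution with $\norm{m_0}_\cM\le R$, and set
$T_0=(2C_0R)^{-1}$. Then $\zeta>T_0$ and $\norm m_\cM\le2R$ on $[0,T_0]$. The
number $N(t)$ of particles satisfies
\[
 \Ex N(t)\lesssim1+t^{-1/(2-2\alpha)},\qquad0<t\le T_0,
\]
with a constant independent of $N(0)$.
\end{lem}

\begin{proof}
The first two assertions follow from \eqref{eq:TV}. In particular,
$\abs q\le1/T_0$ on $[0,T_0]$. Let $r$ be the distance between two initially
consecutive particles. It is absorbed at $0$, and $N(t)$ is the number of these
distances that are still positive.

The process $z(s)=e^{-s/T_0}r(s)$ is a nonnegative supermartingale on
$[0,T_0]$. So $r$ reaches $\pi$ with probability at most $er(0)/\pi$. Until it
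does, \eqref{eq:D} gives $\d\langle z\rangle\ge2cz^{2\alpha}\,\d s$ for some
$c>0$. Put $b=2-2\alpha$, and
\[
 g(\xi)=c_1\int_0^\xi\exp(-\eta^b)\,\d\eta,\qquad
 \ell(s)=\bigl(cb^2(t-s)\bigr)^{1/b},
\]
with $c_1$ chosen so that $g(\infty)=1$. The function $f(s,z)=g(z/\ell(s))$ is
increasing and concave in $z$. Since $g''=-b\xi^{b-1}g'$, it satisfies
$\pd_sf+cz^{2\alpha}\pd_z^2f=0$. Hence $f(s,z(s))$ is a supermartingale until
$r$ reaches $\pi$. It tends to $1$ as $s\uparrow t$ on $\{r(t)>0\}$. Therefore
\[
 \Px(r(t)>0)\le er(0)/\pi+f(0,r(0))\lesssim r(0)\bigl(1+t^{-1/b}\bigr).
\]
The initial distances add up to $2\pi$, and the lemma follows.
\end{proof}

\begin{thm}[Existence of solution]\label{thm:exist}
Let $\alpha\ge\frac12$ and $m_0\in\cM$. There is a regular solution on a
maximal interval $[0,\zeta)$, with $\zeta>0$. For each sufficiently small
$t_0>0$, it is a multipeakon solution on $[t_0,\zeta)$, with explosion time
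$\zeta$.
\end{thm}

\begin{proof}
Divide $\T$ into $N$ equal half-open arcs, and move the $m_0$-mass of each arc
to its left endpoint. Discard particles of zero amplitude. The resulting
measures $m_0^N$ have the same mean as $m_0$, converge weakly to $m_0$, and
satisfy $\norm{m_0^N}_\cM\le\norm{m_0}_\cM$. Hence $u_0^N\to u_0$ in $W^{1,1}$.

By Lemma~\ref{lem:count}, the corresponding solutions $u^N$ exist on a common
interval $[0,T_0]$, with uniformly bounded momenta. In particular, their paths
are continuous in $W^{1,1}$. Apply Proposition~\ref{prop:stab} at the minimum
of $T_0$ and the first time that $\|u^N-u^{N'}\|_{W^{1,1}}\ge\lambda$. This
gives
\[
 \Px\Bigl(\sup_{t\le T_0}\|u^N-u^{N'}\|_{W^{1,1}}\ge\lambda\Bigr)
 \lesssim\lambda^{-1}\|u_0^N-u_0^{N'}\|_{W^{1,1}} .
\]
The slopes are uniformly bounded, so $\{u^N\}$ is Cauchy in probability in
$C([0,T_0];H^1)$. This convergence suffices to pass to the limit in every term
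of \eqref{eq:ito}. The limit $u$ is a regular solution on $[0,T_0]$.

Fix $t_0\in(0,T_0]$ and pass to an almost surely convergent subsequence. By
Lemma~\ref{lem:count} and Fatou's lemma, the number of atoms of $m^N(t_0)$ has
a finite lower limit almost surely. So $m(t_0)$ is a finite sum of Dirac
masses. Continue from $t_0$ with the multipeakon solution, up to its explosion
time $\zeta$. By Theorem~\ref{thm:unique}, the result does not depend on $t_0$,
and it cannot be extended beyond $\zeta$ as a regular solution.
\end{proof}

Taking a sequence $t_0\downarrow0$ proves Theorem~\ref{thm:main}(iii).

\section{The threshold for wave breaking}\label{sec:break}

Let $\alpha\ge\frac12$. In view of Theorem~\ref{thm:exist}, and after
conditioning on $\mathcal F_{t_0}$, we may study a multipeakon solution. A
\emph{gap} is the arc between two consecutive particles. It keeps its identity
when an endpoint merges with a particle outside it. Let $r$ be its length, and
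let $\fq$ be the limit of $q$ at its left endpoint, taken from inside the gap.
The gap lives until $\zeta'$, the minimum of $\zeta$ and the time at which
$r=0$. Since $\pd_xq=au$ on the gap,
\begin{equation}\label{eq:gapq}
 \abs{q-\fq}\lesssim\cE^{1/2}\ \text{ on the gap},\qquad r\fq^2\lesssim\cE .
\end{equation}

\begin{lem}\label{lem:gap}
On $[0,\zeta')$ we have
\[
 \d\fq=\bigl(-\tfrac12\fq^2+b_1\bigr)\d t+\d M_1,\qquad
 \d r=r(\fq+b_2)\,\d t+\d M_2,
\]
where $M_1,M_2$ are local martingales, $\d\langle M_2\rangle=2D(r)\,\d t$, and
\[
 \abs{b_1}+\abs{b_2}+\frac{\d\langle M_1\rangle}{\d t}\lesssim1+\cE .
\]
The constant does not depend on the number of particles.
\end{lem}

\begin{proof}
The equation for $r$ follows from \eqref{eq:peakon}, \eqref{eq:cov} and
\eqref{eq:gapq}. Let $x_i$ be the left endpoint of the gap. Then
$\fq=\sum_jp_jG'(y_j)$, where $y_j\in[0,2\pi)$ represents $x_i-x_j$. Here $G$
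is viewed as a smooth function on $[0,2\pi]$, on which $G''=\Gamma$. We apply
It\^o's formula between collisions; $\fq$ is continuous across them.

The first-order part of the drift is the derivative of $\fq$ along the
deterministic flow. For that flow $\pd_tq=-G''*B=B-\Gamma*B$. By \eqref{eq:B},
the derivative equals
\[
 (\pd_tq+u\pd_xq)(x_i+)=-\tfrac12\fq^2+\tfrac{3a}2u^2(x_i)-(\Gamma*B)(x_i).
\]
The last two terms are $O(\cE)$, since $\Gamma\in H^1$ and
$\norm B_{H^{-1}}\lesssim\cE$.

The second-order part of the drift is $((D\Gamma')*m)(x_i)$. The function
$D\Gamma'$ is Lipschitz on $\T$, because $D$ is Lipschitz and vanishes at the
only possible jump of $\Gamma'$. So this term is $O(\cE^{1/2})$.

Finally, the coefficient of $\d W_k$ is
\[
 \sigma_k(x_i)(\Gamma*m)(x_i)-\int\sigma_k(z)\Gamma(x_i-z)\,m(\d z).
\]
Since $Q_p\lesssim p^{-2}$, the sum of the squares of these coefficients is
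bounded by a multiple of
$\norm{\Gamma*m}_{L^\infty}^2+\norm{\Gamma(x_i-\cdot)m}_{H^{-1}}^2\lesssim\cE$.
\end{proof}

We remove the noise from the slope by setting
\[
 Z=\int_0^tb_1\,\d s+M_1,\qquad\fn=Z-\fq,\qquad
 \text{so that}\quad\frac{\d\fn}{\d t}=\frac12\fq^2 .
\]
The quantity $E=r(1+\fn^2)$ measures the energy in the gap. Let $\tau_R$ be the
minimum of $\zeta'$, $T$, and the first time that $\cE+\abs Z\ge R$. By
\eqref{eq:Emax}, Lemma~\ref{lem:gap} and Doob's inequality,
\begin{equation}\label{eq:tauR}
 \Px(\tau_R<\zeta'\wedge T)\to0\quad\text{as }R\to\infty,
\end{equation}
uniformly over all multipeakon data of bounded energy.

On $[0,\tau_R)$ the drift of $E$ is $r\bigl[\fn\fq^2+(1+\fn^2)(\fq+b_2)\bigr]$.
Since $\fq=Z-\fn$, the terms in $\fn^3$ cancel. Together with \eqref{eq:gapq},
this gives
\begin{equation}\label{eq:gapE}
 \d E=b_3E\,\d t+\frac Er\,\d M_2,\qquad\abs{b_3}+E\lesssim_R1 .
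\end{equation}
Estimates up to $\tau_R$ are obtained below by stopping strictly before
$\zeta'$ and using Fatou's lemma.

\begin{thm}[No wave breaking]\label{thm:global}
If $\frac12\le\alpha\le\frac34$ and $m_0\in\cM$, then $\zeta=\infty$ almost
surely.
\end{thm}

\begin{proof}
By \eqref{eq:gapE} and It\^o's formula,
\[
 \d\sqrt E=\frac12b_3\sqrt E\,\d t-\frac14\sqrt E\,\frac{D(r)}{r^2}\,\d t+\d M .
\]
Since $\sqrt E$ is nonnegative and bounded, we obtain
\[
 \Ex\int_0^{\tau_R}(1+\fn^2)^{1/2}\,\frac{D(r)}{r^{3/2}}\,\d t<\infty .
\]
For $r\le\pi$ we have $D(r)\gtrsim r^{3/2}$, because $\alpha\le\frac34$. For
$r>\pi$ the slope is bounded by \eqref{eq:gapq}. By \eqref{eq:tauR}, it follows
that $\int_0^{\zeta'\wedge T}\abs\fq\,\d t<\infty$ almost surely.

There are only finitely many gaps. Thus \eqref{eq:gapq} and \eqref{eq:Emax}
give $\int_0^{\zeta\wedge T}\norm q_{L^\infty}\,\d t<\infty$. By \eqref{eq:TV}
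there is no explosion up to time $T$, and $T$ is arbitrary.
\end{proof}

This proves Theorem~\ref{thm:main}(i) for $\alpha\ge\frac12$.
Theorem~\ref{thm:leray} now follows from Theorem~\ref{thm:unique} and the last
assertion of Proposition~\ref{prop:reg}. To use the latter, stop when
$\norm m_\cM$ exceeds a large constant, and then remove this stopping by
dominated convergence.

\begin{thm}[Wave breaking]\label{thm:break}
If $\alpha>\frac34$, then the assertions of Theorem~\ref{thm:main}(ii) hold.
\end{thm}

\begin{proof}
\emph{Step 1: the nature of the explosion.}
On $\{\zeta<\infty\}$ the energy is bounded by \eqref{eq:Emax}. Hence $u$ is
bounded, and so is the process $Z$ of each gap. By \eqref{eq:TV} and
\eqref{eq:gapq}, the increasing process $\fn$ is unbounded for some gap. That
gap has $\zeta'=\zeta$, and its slope $\fq=Z-\fn$ tends to $-\infty$.

\smallskip\noindent\emph{Step 2: steep multipeakons break.}
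Fix $K,\eta>0$. Consider a multipeakon with $\cE(u_0)\le K$ and a gap on which,
initially, $\fq\le-\Lambda$ and $r\fq^2\ge1/K$. We claim that
\begin{equation}\label{eq:steep}
 \Px(\zeta\le8/\Lambda)\ge1-2\eta\qquad\text{if }\Lambda\ge\Lambda_0(K,\eta).
\end{equation}
Take $T=1$, and choose $R=R(K,\eta)$ so that the probability in \eqref{eq:tauR}
is at most $\eta$. Let $\Lambda>\max(2R,8)$. On $[0,\tau_R)$ we have
$\fn\ge\Lambda$ and $\d\fn/\d t\ge\fn^2/8$. Consequently,
\[
 \tau_R\le\frac8\Lambda,\qquad
 \int_0^{\tau_R}\fn^{4-4\alpha}\,\d t
 \le8\int_\Lambda^\infty s^{2-4\alpha}\,\d s\lesssim\Lambda^{3-4\alpha}.
\]
Let $\vartheta$ be the first time that $E\le E(0)/3$. Before
$\tau_R\wedge\vartheta$,
\[
 \d\log E=\Bigl(b_3-\frac{D(r)}{r^2}\Bigr)\d t+\frac{\d M_2}r,\qquad
 \frac{D(r)}{r^2}\lesssim r^{2\alpha-2}\lesssim_K\fn^{4-4\alpha}.
\]
So both the total drift and the quadratic variation of $\log E$ are
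$O(\Lambda^{-1}+\Lambda^{3-4\alpha})$. By Doob's inequality,
$\Px(\vartheta<\tau_R)\le\eta$ for large $\Lambda$.

Outside the two exceptional events, $\zeta'=\tau_R\le8/\Lambda$ and
$E\ge E(0)/3$ on $[0,\zeta')$. If $\zeta'<\zeta$, then $r\to0$ while $\fn$
stays bounded, so $E\to0$. This is impossible. Thus $\zeta=\zeta'$, which
proves \eqref{eq:steep}.

\smallskip\noindent\emph{Step 3: smooth data.}
Let $\chi\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. For large
$\Lambda$ and $\abs x\le\pi$, set
\[
 u_0(x)=-\Lambda\chi(\Lambda^2x)\sinh x\quad(a=1),\qquad
 u_0(x)=-\Lambda\chi(\Lambda^2x)\,x\quad(a=0).
\]
Then $\cE(u_0)\lesssim1$. On $I=(-\Lambda^{-2},\Lambda^{-2})$ we have $m_0=0$
and $\pd_xu_0\le-\Lambda$.

For large $N$, the approximations in the proof of Theorem~\ref{thm:exist} have
no particle in $\frac34I$. The two particles adjacent to this arc have
uniformly bounded drifts, and martingale parts with quadratic variation
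$2\nu t$. The other particles cannot pass them. So, for small $t_0$, we have
$m^N(t_0)=0$ on $\frac12I$ with probability at least $1-\eta$, uniformly in
$N$. The same then holds for the limit $m(t_0)$.

Moreover, $u$ is continuous in $H^1$ at $t=0$. Recall \eqref{eq:gapq}, and
decrease $t_0$ so that $t_0\le1/\Lambda$ and $u(t_0)$ is close to $u_0$ with
probability at least $1-\eta$. With probability at least $1-2\eta$, the
multipeakon $u(t_0)$ then has energy bounded by an absolute constant, and a gap
with $r\ge\Lambda^{-2}$ and $\fq\le-\Lambda/2$. By \eqref{eq:steep},
$\Px(\zeta\le17/\Lambda)\ge1-4\eta$ for large $\Lambda$.
\end{proof}

\section{Well-posedness for $\alpha<\frac12$}\label{sec:rough}

We now prove Theorem~\ref{thm:rough}. If $m_0\in\cM$ then $u_0$ is Lipschitz,
so this also completes the proof of Theorem~\ref{thm:main}. Fix
\[
 0<s<\tfrac12-\alpha,\qquad\varrho=2-\alpha-s>\tfrac32 .
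\]
For an integer $J\ge2$, put $H(j)=\jb j^{-2s}$, $H_J=(H-H(J))_+$ and
$h_J=H_J\one_{\{j\ne0\}}$.

\begin{lem}\label{lem:weight}
There are $c,C>0$ and $\delta\in(0,1)$, independent of $J$, such that
\[
 Lh_J(l)\le\jb l^{-2s-2\alpha}
 \bigl(-c+C\one_{\{\abs l\le C\}}+C\one_{\{\abs l\ge\delta J\}}\bigr).
\]
\end{lem}

\begin{proof}
The case $l=0$ is trivial, and $Lh_J(l)\le LH_J(l)$ for $l\ne0$. Since
$2\alpha<1$ and $2s<1$, dominated convergence of Riemann sums gives, as
$\abs l\to\infty$,
\begin{align*}
 \abs l^{2s+2\alpha}LH(l)&\to
 \theta\int_\R\frac{\abs y^{-2s}-1}{\abs{y-1}^{1+2\alpha}}\,\d y\\
 &=\theta\int_{-1}^1\frac{(\abs y^{-2s}-1)(1-\abs y^{2s+2\alpha-1})}
 {\abs{y-1}^{1+2\alpha}}\,\d y<0 .
\end{align*}
In the second line we substituted $y\mapsto1/y$ on $\abs y>1$. The sign comes
from $2s+2\alpha<1$.

The increments of $H-H_J=\min(H,H(J))$ over a step $p$ are
$O(J^{-2s}\min(1,\abs p/J))$. So $\abs{L(H-H_J)}\lesssim J^{-2s-2\alpha}$. This
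is absorbed by the negative term when $C<\abs l<\delta J$ and $\delta$ is
small, and it is admissible for all other $\abs l\le2J$. For $\abs l>2J$,
\[
 LH_J(l)=\sum_{\abs j<J}Q_{l-j}H_J(j)\lesssim\abs l^{-1-2\alpha}J^{1-2s}
 \lesssim\abs l^{-2s-2\alpha}.\qedhere
\]
\end{proof}

For $N\le\infty$, we consider the equation
\begin{equation}\label{eq:approx}
 \d m+\pd_xB(u)\,\d t+\sum_{\abs k\le N}\pd_x(\sigma_km)\,\d W_k
 =\nu\,\pd_x^2m\,\d t .
\end{equation}
For finite $N$, this is \eqref{eq:main} with a smooth noise and a positive
viscosity $\nu-\nu_N$, where $2\nu_N=\sum_{\abs p\le N}Q_p$. Let $\Pi_J$ be the
projection onto the frequencies $\abs j\ge\delta J$.

\begin{prop}\label{prop:stab2}
Let $u_1,u_2$ solve \eqref{eq:approx} with $N=N_1,N_2$, where
$N_1\le N_2\le\infty$. If $N_1<N_2$, assume that $J\le N_1/2$. Suppose that on
$[0,\tau]$, with $\tau\le T$, we have $\norm{u_i}_{H^1}\le R$ and
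$u_i\in L^2(0,\tau;H^\varrho)$. Put
\[
 v=u_1-u_2,\quad z=u_1+u_2,\quad w=m_1-m_2,\quad
 Y=\cE_{h_J}(w)+\abs{\hat w(0)}^2 .
\]
Then $Y\lesssim\norm v_{H^{1-s}}^2\lesssim Y+J^{-2s}$, and
\begin{multline}\label{eq:dY}
 \d Y+c\norm v_{H^\varrho}^2\,\d t\le
 C\bigl(1+\norm z_{H^{3/2}}^2\bigr)\norm v_{H^{1-s}}^2\,\d t\\
 +C\sum_{i=1,2}\norm{\Pi_Ju_i}_{H^\varrho}^2\,\d t+\d M .
\end{multline}
If, in addition, $v(0)=0$ and $\int_0^\tau\norm{u_i}_{H^\varrho}^2\,\d t\le R$,
then
\begin{equation}\label{eq:prob}
 \Px\Bigl(\sup_{t\le\tau}Y>\lambda\Bigr)\lesssim\frac1\lambda\Bigl(J^{-2s}
 +\sum_{i=1,2}\Ex\int_0^\tau\norm{\Pi_Ju_i}_{H^\varrho}^2\,\d t\Bigr).
\end{equation}
\end{prop}

\begin{proof}
The bounds on $Y$ hold because $h_J\le H$, and $h_J\gtrsim H$ for
$0<\abs j\le J/2$.

We repeat the proof of Lemma~\ref{lem:fourier} for $w$. As $h_J\ge0$, the noise
modes $\abs k\le N_1$ and the term $\nu\pd_x^2w$ contribute at most
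\[
 \sum_lLh_J(l)\abs{\hat w(l)}^2\le-c\norm v_{H^\varrho}^2
 +C\norm v_{H^{1-s}}^2+C\norm{\Pi_Jv}_{H^\varrho}^2,
\]
by Lemma~\ref{lem:weight}. The modes $N_1<\abs k\le N_2$ act only on $m_2$.
Their contribution is at most
\[
 \sum_l\abs{\hat m_2(l)}^2\sum_{\abs{l-j}>N_1}h_J(j)Q_{l-j}
 \lesssim\sum_{\abs l\ge J}\abs{\hat m_2(l)}^2\abs l^{-1-2\alpha}J^{1-2s}
 \lesssim\norm{\Pi_Ju_2}_{H^\varrho}^2 .
\]
The nonlinear flux is
$F=\frac{3a}2zv+\frac12\pd_xz\,\pd_xv-\frac12\pd_x^2(zv)$. Since
$\alpha-s-1<-\frac12$ and $H^{1-s}\subset L^\infty$,
\begin{align*}
 \abs{\cN_{h_J}}&\lesssim\norm v_{H^\varrho}\norm F_{H^{\alpha-s-1}}
 \lesssim\norm v_{H^\varrho}
 \bigl(\norm{zv}_{H^{3/2}}+\norm{\pd_xz\,\pd_xv}_{L^1}\bigr)\\
 &\lesssim\norm v_{H^\varrho}\bigl(\norm z_{H^{3/2}}\norm v_{H^{1-s}}
 +\norm z_{H^1}\norm v_{H^{3/2}}\bigr).
\end{align*}
Interpolate $H^{3/2}$ between $H^{1-s}$ and $H^\varrho$, and use Young's
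inequality. This proves \eqref{eq:dY}.

For \eqref{eq:prob} we use an elementary form of the stochastic Gronwall
argument, cf.~\cite{Sch,HKP2}. The process
$A=C\int_0^t(1+\norm z_{H^{3/2}}^2)\,\d t'$ is bounded on $[0,\tau]$. If $C$ is
large, \eqref{eq:dY} gives
\[
 0\le e^{-A}Y\le J^{-2s}A
 +C\sum_i\int_0^t\norm{\Pi_Ju_i}_{H^\varrho}^2\,\d t'+M .
\]
Take expectations at the first time that $Y$ exceeds $\lambda$, using
localisation and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
\emph{Step 1: uniqueness.}
Given two regular solutions, choose $s$ so close to $\frac12-\alpha$ that both
are in $L^2(0,\tau;H^\varrho)$. Localise, and send $J\to\infty$ in
\eqref{eq:prob} with $N_1=N_2=\infty$.

\smallskip\noindent\emph{Step 2: approximate solutions.}
We use the variational theory of \cite{KR}. In a Gelfand triple
$V\subset\mathcal H\subset V'$, an equation with a coercive linear part and a
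Lipschitz nonlinearity $\mathcal H\to V'$ has a unique solution in
$C([0,T];\mathcal H)\cap L^2(0,T;V)$. Moreover, It\^o's formula holds for the
square of its $\mathcal H$-norm.

For finite $N$, consider \eqref{eq:approx} in the triple
$L^2\subset H^{-1}\subset H^{-2}$, with $\norm m_{H^{-1}}^2=\cE(u)$, and
restricted to mean zero if $a=0$. The linear part is coercive, since
$\nu>\nu_N$. The map $m\mapsto\pd_xB(u)$ is Lipschitz from bounded sets of
$H^{-1}$ into $H^{-2}$. Truncating it gives a local solution $u^N$. Since
$\int u\,\pd_xB(u)\,\d x=0$ for $u\in H^2$,
\[
 \d\cE(u^N)+2(\nu-\nu_N)\norm{m^N}_{L^2}^2\,\d t\le2\nu\,\cE(u^N)\,\d t+\d M .
\]
Thus $u^N$ is global and satisfies \eqref{eq:Emax}.

Let $\tau$ be the minimum of $T$ and the first time that
$\norm{u^N}_{H^1}>R$. Then $\Ex\int_0^\tau\norm{u^N}_{H^2}^2\,\d t<\infty$.
Apply \eqref{eq:dY} with $u_1=u^N$, $u_2=0$ and $N_1=N_2=N$. Absorb the
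$H^{3/2}$ norm by interpolation, take expectations, and send $J\to\infty$. We
get $\Ex\int_0^\tau\norm{u^N}_{H^\varrho}^2\,\d t\lesssim1$, uniformly in $N$.
Since $s$ may be taken arbitrarily small, $\{u^N\}$ is bounded in probability
in
\[
 L^\infty(0,T;H^1)\cap L^2(0,T;H^{\varrho'})
 \qquad\text{for every }\varrho'<2-\alpha .
\]

\smallskip\noindent\emph{Step 3: convergence.}
Let $\varrho<\varrho'<2-\alpha$. Stop $u^{N_1}$ and $u^{N_2}$ when one of the
two norms just displayed becomes large. By Step 2, the probability of stopping
before $T$ is uniformly small. With $J=\lfloor N_1/2\rfloor$, the right-hand
side of \eqref{eq:prob} is
$O\bigl(\lambda^{-1}(J^{-2s}+J^{-2(\varrho'-\varrho)})\bigr)$. So $\{u^N\}$ is
Cauchy in probability in $C([0,T];H^{1-s})$, and by interpolation in
$L^2(0,T;H^\varrho)$.

The limit $u$ inherits the bounds of Step 2, and is therefore weakly continuous
in $H^1$. Convergence in $L^2(0,T;H^{3/2})$ allows us to pass to the limit in
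each mode of \eqref{eq:approx}. Hence $u$ is a global regular solution.

\smallskip\noindent\emph{Step 4: boundedness of the slope.}
Fix $N<\infty$ and $t_0\ge0$. Write $u=u^N$, and localise so that
$\norm u_{H^1}$ is bounded. For $t\ge t_0$, solve the linear equations
\begin{align*}
 \d\rho+\pd_x(u\rho)\,\d t+\sum_{\abs k\le N}\pd_x(\sigma_k\rho)\,\d W_k
 &=\nu\,\pd_x^2\rho\,\d t,\\
 \d y+u\,\pd_xy\,\d t+\sum_{\abs k\le N}\sigma_k\pd_xy\,\d W_k
 &=\nu\,\pd_x^2y\,\d t+\tfrac12(q^2-au^2)\,\d t
\end{align*}
in the triple $H^1\subset L^2\subset H^{-1}$. As initial values, take
$\rho(t_0)=1$, and let $y(t_0)$ be the mean-zero primitive of
$m(t_0)-\hat m(0)$.

By \eqref{eq:B}, the processes $m$ and $\hat m(0)\rho+\pd_xy$ solve the same
linear equation in $L^2\subset H^{-1}\subset H^{-2}$. Multiplication by $u$ is
bounded on $H^{-1}$, so this equation has a unique solution, and the two
processes agree.

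The equations for $\rho$ and $y$ are strictly parabolic with bounded
coefficients. They therefore obey the weak maximum principle \cite{Kry}:
nonpositive data and sources give a nonpositive solution. Thus $\rho\ge0$, and
$\norm\rho_{L^1}=1$ by conservation of the mean. Also,
\[
 \norm{y(t)}_{L^\infty}\le\norm{y(t_0)}_{L^\infty}
 +\frac12\int_{t_0}^t\norm{q^2-au^2}_{L^\infty}\,\d t' .
\]
Using \eqref{eq:vy}, we conclude that, uniformly in $N$,
\[
 \sup_{t_0\le t\le T}\norm{u^N(t)}_{W^{1,\infty}}\lesssim
 \norm{u^N(t_0)}_{W^{1,\infty}}
 +\int_{t_0}^T\norm{u^N}_{W^{1,\infty}}^2\,\d t .
\]
Recall that $H^\varrho\subset W^{1,\infty}$. Along a subsequence, the
right-hand side converges almost surely to a finite limit for almost every
$t_0$, and also for $t_0=0$ if $u_0$ is Lipschitz. By lower semicontinuity,
$\pd_xu$ is bounded on $[t_0,T]\times\T$.
\end{proof}

\end{document}
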